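\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Lat}{\mathbb L}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Piv}{Piv}

\begin{document}

\title{\bf Nodal lines and the Harris criterion}
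\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that long-range correlations take a planar Gaussian field out of the universality class of Bernoulli percolation, in the whole range predicted by Weinrib and Halperin. More precisely, let $f$ be a stationary, positively correlated, non-degenerate Gaussian field on $\R^2$ whose covariance is of order $|x|^{-\alpha}$ at infinity. If $\alpha<3/2$, the joint crossing probabilities of the nodal domains of $f$ do not converge to those of critical percolation. The size of the discrepancy does not depend on the amplitude of the tail, so arbitrarily weak disorder of this kind changes the large-scale behaviour of the triangular lattice. The main tool is a local lemma which bounds from below the probability that many positive and negative crossings occur together, using only the sign and the size of the covariance.
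\end{abstract}

\tableofcontents

\section{Introduction}

The nodal lines of a planar Gaussian field with rapidly decaying correlations are expected to have the same scaling limit as the interfaces of critical percolation. Physicists predicted forty years ago that this breaks down when the correlations decay more slowly than $|x|^{-3/2}$. This paper proves the breakdown, up to the predicted exponent and for a general class of fields. The opposite statement, that faster decay does give the percolation limit, is not proved here.

We begin by reviewing the two subjects involved. We then state the results, describe the proof and list what remains open.

\paragraph{Percolation of nodal lines.}
Beffara and Gayet \cite{BG} proved Russo--Seymour--Welsh (RSW) estimates for the nodal lines of the Bargmann--Fock field, and of positively correlated fields whose covariance is $O(|x|^{-\alpha})$ with $\alpha>325$. They asked whether these lines converge to $SLE(6)$, as do the interfaces of critical site percolation on the triangular lattice \cite{Smirnov,CN}. The exponent $325$ was lowered to $16$ in \cite{BM}, to $4$ in \cite{RV} and to $2$ in \cite{MV}. For nodal domains no decay is needed at all \cite{KT}, and Muirhead \cite{Mu2} obtained RSW estimates for nodal lines for every $\alpha>0$, in a class of scale mixtures. Box-crossing estimates therefore do not see the boundary of the universality class.

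\paragraph{The Harris criterion.}
Harris \cite{Harris} gave a heuristic rule for deciding whether disorder changes a critical point. Weinrib and Halperin \cite{WH,Weinrib} extended it to disorder with covariance of order $|x|^{-\alpha}$. In a box of size $R$, such disorder moves the effective level by about $R^{-\alpha/2}$, while the critical window of planar percolation has width $R^{-3/4}$. The prediction is that the model is in the Bernoulli class for $\alpha>3/2$, and in another class, with correlation length exponent $\nu=2/\alpha$, for $\alpha<3/2$. See \cite{IK,JGRS} for further physical arguments and simulations, and \cite{MS,Mu2} for the conjecture in the setting of smooth fields.

The closest rigorous results concern levels near the critical one. Chayes, Chayes, Fisher and Spencer \cite{CCFS} proved $\nu\ge2/d$ for independent disorder. Muirhead and Severo \cite{MS} proved $\nu\ge2/\alpha$ for the planar field with Cauchy kernel and $\alpha\le1$. For the Gaussian free field on certain transient metric graphs, $\nu=2/\alpha$ is a theorem \cite{DPR}. A bound on $\nu$ does not by itself restrict the scaling limit at level zero. In Bernoulli percolation the link between the two is Kesten's scaling relation \cite{Kesten}, whose proof uses independence throughout.

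\paragraph{The main result.}
Write $\Lambda_r=[-r,r]^2$ and $e_1=(1,0)$. Throughout, $f$ is a centred, almost surely continuous Gaussian field on $\R^2$ whose law is invariant under the translations of some lattice $\Lat$ containing $e_1$. This covers stationary fields as well as interpolations of lattice fields. We denote its covariance by $K(x,y)$ and its Cameron--Martin space by $\cH$.

\begin{definition}\label{def}
Let $\alpha\in(0,2)$ and $A\ge1$. The field $f$ is of \emph{type $(\alpha,A)$} if it satisfies the following conditions.
\begin{enumerate}
\item (Positivity) $K\ge0$.
\item (Polynomial tail) There are $a,r_*>0$ such that
\[
a^2|x-y|^{-\alpha}\le K(x,y)\le Aa^2|x-y|^{-\alpha}\qquad\text{whenever }|x-y|\ge r_*.
\]
\item (Non-degeneracy) For every $r>0$ there is $h\in\cH$ with $h\ge0$ on $\R^2$, $h\ge1$ on $\Lambda_r$, and $h(x)=O(|x|^{-3})$.
\end{enumerate}
\end{definition}

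For a stationary field, the last condition holds as soon as the spectral measure dominates a positive multiple of Lebesgue measure near the origin; see Appendix~\ref{app}. We assume neither isotropy, nor smoothness, nor a finite-range decomposition.

A \emph{connection} is a triple $(D,\gamma,\gamma')$, where $D$ is a compact polygon, possibly with holes, and $\gamma,\gamma'$ are disjoint segments of $\partial D$. A \emph{pattern} $\cP$ is a finite family of connections, each carrying a sign. We write $R\cP$ for the event that, for each of these connections, some path in $RD$ joins $R\gamma$ to $R\gamma'$ and $f$ has the prescribed strict sign along it.

Let $\T=\Z+e^{i\pi/3}\Z$ be the triangular lattice, and let $\Prob_\T$ be the law of the piecewise affine interpolation of independent standard normal variables on $\T$. Under $\Prob_\T$, the signs form critical site percolation.

\begin{theorem}\label{main}
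Let $0<\alpha<3/2$ and $A\ge1$. There are $\delta>0$ and patterns $\cP_1,\dots,\cP_5$, depending only on $\alpha$ and $A$, such that every field of type $(\alpha,A)$ satisfies
\[
\limsup_{R\to\infty}\ \max_{1\le i\le5}\ \big|\Prob[R\cP_i]-\Prob_\T[R\cP_i]\big|\ge\delta.
\]
\end{theorem}

\begin{remark}
The probabilities $\Prob_\T[R\cP]$ converge to the corresponding probabilities for the scaling limit of percolation, that is, for $CLE(6)$; see \cite{CN,SS} and \cite[Section 2]{GPS}. In this sense the nodal lines of $f$ do not converge to $CLE(6)$. The theorem concerns joint crossing probabilities, and does not assert that Cardy's formula fails for a single quad.

We deduce it from Theorem~\ref{general}, which holds for every $\alpha<2$. That theorem says that if crossings of distant regions become independent at large scales, then the four-arm exponent of any scaling limit is at least $2-\alpha/2$. The exponent of percolation is $5/4$, which is where $3/2$ comes from.
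\end{remark}

Since $\delta$ does not depend on $a$, the theorem applies uniformly to tails of arbitrarily small amplitude.

\begin{corollary}\label{cor}
For $0<\alpha<3/2$, the conclusion of Theorem~\ref{main} holds for the following models, with patterns and a constant $\delta$ that depend only on $\alpha$.
\begin{enumerate}
\item The field with Cauchy kernel $(1+|x-y|^2)^{-\alpha/2}$.
\item For every $\ep>0$, the perturbation of the Bargmann--Fock field with covariance
\[
e^{-|x-y|^2/2}+\ep(1+|x-y|^2)^{-\alpha/2}.
\]
\item For every $\ep>0$, annealed site percolation on $\T$ in which, given $g$, each site $v$ is open independently with probability $\Phi(\ep g(v))$. Here $\Phi$ is the standard normal distribution function, and $g$ is any stationary centred Gaussian field on $\T$ whose covariance is non-negative and asymptotic to $|x-y|^{-\alpha}$.
\end{enumerate}
\end{corollary}

\paragraph{Outline of the argument.}
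Suppose that $f$ had the crossing probabilities of percolation in the limit. We count the boxes of bounded size that are pivotal for the crossing of $\Lambda_R$ in two ways. The Cameron--Martin formula shows that there are at most $R^{\alpha/2+o(1)}$ of them on average; this is the argument of \cite{CCFS,MS}. On the other hand, each large annulus of fixed ratio $M$ is crossed by four alternating arms with probability $M^{-5/4+o(1)}$. If these probabilities could be multiplied over all scales, there would be $R^{3/4-o(1)}$ pivotal boxes, a contradiction for $\alpha<3/2$.

The difficulty is the multiplication. It involves about $\log R$ events, whose intersection has polynomially small probability, so additive decoupling errors are of no use. Moreover the FKG inequality works in the wrong direction between positive and negative arms.

We proceed in two steps. First we use the \emph{lower} bound on $K$. If distant crossings are asymptotically independent, then an arm at scale $r$ typically survives a change of level by any fixed multiple of $r^{-\alpha/2}$ (Proposition~\ref{margin}). We then use the \emph{upper} bound on $K$: arms with such a margin can be combined over any number of scales, losing only a factor $2$ per scale.

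\paragraph{A local lemma.}
The second step rests on the following statement, which needs no stationarity. A functional is called \emph{$\lambda$-Lipschitz on $D$} if it depends only on the restriction of the field to $D$ and is $\lambda$-Lipschitz for the supremum norm on $D$.

\begin{theorem}\label{local}
Let $f$ be a continuous centred Gaussian field with covariance $K\ge0$, and let $J$ be a finite set. For $k\in J$, let $U_k$ be increasing and $\lambda_k$-Lipschitz on a compact set $D_k^+$, and let $V_k$ be decreasing and $\lambda_k$-Lipschitz on a compact set $D_k^-$, both with values in $[0,1]$. For $j\ne k$, let $\kappa_{jk}$ be the maximum of $K$ on $(D_j^+\times D_k^-)\cup(D_j^-\times D_k^+)$. Suppose that for some $p>0$ and every $k\in J$,
\[
\E[U_k(f)V_k(f)]\ge p\qquad\text{and}\qquad\sum_{j\ne k}\lambda_j\lambda_k\kappa_{jk}\le\frac{p^2}{8}.
\]
Then $\E\big[\prod_{k\in J}U_k(f)V_k(f)\big]\ge(p/2)^{|J|}$.
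\end{theorem}

Domains of the same sign may overlap, which is what allows paths to be glued. The proof combines two known ideas. One is Gaussian interpolation, as used by Pitt \cite{Pitt} for the FKG inequality and by Muirhead \cite{Mu1} to decouple Lipschitz functions of thresholds; see also \cite{BMR}. The other is the induction behind the lopsided Lov\'asz local lemma \cite{ES}.

\paragraph{Questions.} The following points are not settled by this paper.
\begin{itemize}
\item {\bf Do correlations survive in the limit for every $\alpha<3/2$?}
Theorem~\ref{general} shows that either they do, or the four-arm probabilities are smaller than those of percolation along a sequence of scales. Both are expected, together with $\nu=2/\alpha$.

\item {\bf What happens for $\alpha\ge3/2$?}
In this range the inequality of Theorem~\ref{general} is compatible with the exponent $5/4$, and we obtain no information on the limit.

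\item {\bf Can positivity be removed?}
It is used at every step of the proof. In particular we say nothing about the random plane wave, which is conjectured to be in the Bernoulli class in spite of its slowly decaying, oscillating covariance \cite{BS}.
\end{itemize}

\paragraph{Structure of the article.}
Section~\ref{arms} defines the four-arm events and recalls their probability for Bernoulli percolation. Section~\ref{gauss} contains the Gaussian estimates, namely the margin of a crossing and the number of pivotal boxes. In Section~\ref{proof} we prove Theorem~\ref{main}, taking Theorem~\ref{local} for granted; the latter is proved in Section~\ref{prooflocal}. The appendix treats the examples.

\section{Four-arm events}\label{arms}

\subsection{Definitions}

Fix an integer $M\ge5$. For $r>0$, define an inner corridor, an outer corridor and a square gate by
\begin{gather*}
I(r)=[2r,4r]\times[-\tfrac r2,\tfrac r2],\qquad
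O(r)=[Mr,3Mr]\times[-\tfrac{Mr}2,\tfrac{Mr}2],\\
G(r)=[2Mr,3Mr]\times[-\tfrac{Mr}2,\tfrac{Mr}2],
\end{gather*}
and attach the two corridors to an annulus:
\[
D(r)=I(r)\cup\big(\Lambda_{Mr}\setminus\operatorname{int}\Lambda_{4r}\big)\cup O(r).
\]
An \emph{eastern arm} at scale $r$ consists of a \emph{long path} in $D(r)$ from the left side of $I(r)$ to the right side of $O(r)$, together with a top-to-bottom crossing of $G(r)$. Northern, western and southern arms are obtained by rotation. We use the following notation.
\begin{itemize}
\item $D^+(r)=D(r)\cup(-D(r))$, and $D^-(r)$ is its rotation by $\pi/2$. Both lie in $\Lambda_{3Mr}$.
\item $T_r^+(f)$ is the supremum, over all pairs made of an eastern and a western arm, of the minimum of $f$ on the pair. Similarly $T^-_r(f)$ is defined with $-f$ and with northern and southern arms.
\item $\cA^\pm(r)=\{T_r^\pm(f)>0\}$ and $\cA(r)=\cA^+(r)\cap\cA^-(r)$.
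\item $c^\pm(r)$ is the covariance of the indicators of $\cA^\pm(r)$ and of its translate by $12Mr\,e_1$.
\end{itemize}
Each of these events has the form $r\cP$ for a pattern $\cP$ depending only on $M$.

Call a functional $T$ a \emph{threshold on $D$} if it depends only on the restriction to $D$, is increasing, and satisfies $T(u+c)=T(u)+c$ for constants $c$. A threshold is $1$-Lipschitz on $D$. The functionals $u\mapsto T^+_r(u)$ and $u\mapsto T_r^-(-u)$ are thresholds on $D^+(r)$ and $D^-(r)$ respectively.

\begin{lemma}\label{geometry}
Let $r_k=M^{k-1}r_1$.
\begin{enumerate}
\item If $j<k$, the distance between $D^\pm(r_j)$ and $D^\mp(r_k)$ is at least $r_k$.
\item The union of eastern arms at scales $r_1,\dots,r_n$ contains a path from $\Lambda_{2r_1}$ to the right side of $O(r_n)$ that stays in $\Lambda_{r_{n+1}}\cup O(r_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $D^+(r_j)$ lies in $[-3r_k,3r_k]\times[-r_k,r_k]$, whereas every $x\in D^-(r_k)$ satisfies $|x_1|\ge4r_k$ or $|x_2|\ge2r_k$. The other case of the first assertion follows by rotation.

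The part of $D(r_k)$ where $x_1\ge2r_{k+1}$ is the gate $G(r_k)$, so the long path at scale $r_k$ crosses this gate from left to right. The gate is also the left half of $I(r_{k+1})$, and this corridor meets the rest of $D(r_{k+1})$ only along its right side. Hence the long path at scale $r_{k+1}$ crosses the gate from left to right too. Both paths meet the top-to-bottom crossing of $G(r_k)$, so the union of the arms is path-connected. It is contained in $\Lambda_{r_{n+1}}\cup O(r_n)$ because $M\ge5$.
\end{proof}

\subsection{The Smirnov--Werner theorem}

The only input from Bernoulli percolation is the following standard estimate.

\begin{proposition}[Kesten, Smirnov--Werner]\label{bernoulli}
For every $\ep>0$ and every large enough $M$,
\[
\liminf_{r\to\infty}\Prob_\T[\cA(r)]\ge M^{-5/4-\ep}.
\]
\end{proposition}

\begin{proof}
Let $\pi_4(s,t)$ be the probability that four lattice paths of alternating colours cross $\Lambda_t\setminus\Lambda_s$. Smirnov and Werner \cite{SW} proved that
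\[
\liminf_{s\to\infty}\pi_4(s,ms)=m^{-5/4+o(1)}\qquad\text{as }m\to\infty;
\]
see also \cite[Section 5]{Nolin}. By Kesten's separation theorem (\cite{Kesten}, \cite[Theorem 11]{Nolin}), asking the paths to be well separated and to end on prescribed macroscopic segments of the two boundaries only changes this probability by a bounded factor.

Apply this in $\Lambda_{Mr/2}\setminus\Lambda_{8r}$, with short segments around the four half-axes. By RSW and the FKG inequality for locally monotone events \cite[Proposition 12 and Lemma 13]{Nolin}, the paths can be prolonged through the corridors, and the four gates crossed, at the cost of another factor independent of $M$ and $r$. Finally, the interpolated field has constant sign along a monochromatic lattice path.
\end{proof}

\section{Gaussian fields}\label{gauss}

In this section $f$ is of type $(\alpha,A)$ with $\alpha\in(0,2)$. Dividing $f$ by $a$ does not change its signs, so from now on $a=1$. Note that $K$ is bounded, since the variance is continuous and periodic.

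\subsection{Cameron--Martin shifts}

To each $h\in\cH$ corresponds a centred Gaussian variable $\xi_h$, linear in $h$, with variance $\|h\|^2$ and $\E[\xi_hf(x)]=h(x)$. The law of $f+h$ has density $\exp(\xi_h-\|h\|^2/2)$ with respect to that of $f$; see \cite{Janson}. Therefore, for every event $\cE$,
\begin{equation}\label{deriv}
\partial_h\Prob[\cE]:=\frac{d}{ds}\Big|_{s=0}\Prob[f+sh\in\cE]=\E[\mathbf 1_\cE\,\xi_h].
\end{equation}
This quantity is linear in $h$ and at most $\|h\|$. It is non-negative if $\cE$ is increasing and $h\ge0$ on a set that determines $\cE$.

\begin{lemma}\label{shift}
There is $C_1=C_1(\alpha,A)\ge1$ such that, for every large enough $\rho$, some unit vector $w_\rho\in\cH$ satisfies
\[
C_1^{-1}\rho^{-\alpha/2}\le w_\rho\le C_1\rho^{-\alpha/2}\quad\text{on }\Lambda_\rho.
\]
\end{lemma}

\begin{proof}
Let $u(x)$ be the average of $K(x,y)$ over $y\in\Lambda_\rho$. Then $u\in\cH$, and $\|u\|^2$ is the average of $u$ over $\Lambda_\rho$. Let $x\in\Lambda_\rho$ with $\rho$ large. At least half of the points $y$ satisfy $r_*\le|x-y|\le3\rho$, so $u(x)\ge\frac12(3\rho)^{-\alpha}$. Conversely, since $\alpha<2$, the points with $|x-y|\ge r_*$ contribute at most $C(\alpha)A\rho^{-\alpha}$ to $u(x)$, and the others contribute $O(\rho^{-2})=o(\rho^{-\alpha})$. Take $w_\rho=u/\|u\|$.
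\end{proof}

\subsection{Interpolation}\label{interp}

Let $(X^0,Y^0)$ and $(X^1,Y^1)$ be two independent centred Gaussian vectors such that $X^0,X^1$ have the same law and $Y^0,Y^1$ have the same law. Put $C^i(x,y)=\E[X^i_xY^i_y]$ and
\[
(X^s,Y^s)=\sqrt{1-s}\,(X^0,Y^0)+\sqrt s\,(X^1,Y^1).
\]
The laws of $X^s$ and of $Y^s$ do not depend on $s$. For smooth bounded $F,G$ with bounded derivatives, Gaussian integration by parts gives the classical formula
\begin{multline}\label{formula}
\E[F(X^1)G(Y^1)]-\E[F(X^0)G(Y^0)]\\
=\int_0^1\sum_{x,y}(C^1-C^0)(x,y)\,\E[\partial_xF(X^s)\,\partial_yG(Y^s)]\,ds.
\end{multline}

We apply it to functionals of continuous fields by discretizing. Let $U$ be $\lambda$-Lipschitz on a compact set $D$, with values in $[0,1]$. Choose an $\eta$-net $x_1,\dots,x_N$ of $D$ and a continuous partition of unity $(\chi_i)$ on $D$, with $\chi_i$ supported within distance $2\eta$ of $x_i$. Let $U_\eta$ be the convolution of $z\mapsto U(\sum_iz_i\chi_i)$ with a smooth probability density supported in $[-\eta,\eta]^N$. Then $U_\eta$ is smooth with bounded derivatives, takes values in $[0,1]$, inherits the monotonicity of $U$, and satisfies
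\begin{equation}\label{gradient}
\sum_i|\partial_iU_\eta|\le\lambda.
\end{equation}
Moreover $U_\eta(u(x_1),\dots,u(x_N))\to U(u)$ as $\eta\to0$, for every continuous $u$. By dominated convergence, inequalities between expectations pass from $U_\eta$ to $U$.

We write $\langle t\rangle=\min(1,\max(0,t))$.

\subsection{Independence forces a margin}

The next proposition says that a crossing which is sensitive to a change of level of order $\rho^{-\alpha/2}$ must be correlated with a distant copy of itself.

\begin{proposition}\label{margin}
For every $B>0$ there is $C_2=C_2(\alpha,A,B)$ such that, for every large enough integer $\rho$ and every threshold $T$ on $\Lambda_\rho$,
\[
\Prob\big[0<T(f)\le B\rho^{-\alpha/2}\big]\le C_2\,\Cov\big(\mathbf 1_{T(f)>0},\mathbf 1_{T(f')>0}\big)^{1/2},
\]
where $f'=f(\cdot+4\rho e_1)$.
\end{proposition}

\begin{proof}
Let $\theta=7^{-\alpha/2}/C_1<1$ and $h=\theta w_\rho$. For $x,y\in\Lambda_\rho$ we have $2\rho\le|x-y-4\rho e_1|\le7\rho$, so for large $\rho$,
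\begin{equation}\label{cross}
h(x)h(y)\le(7\rho)^{-\alpha}\le K(x,y+4\rho e_1).
\end{equation}
The continuous field $g=f-(1-\sqrt{1-\theta^2})\,\xi_{w_\rho}w_\rho$ has covariance $K(x,y)-h(x)h(y)$. Let $g'$ be an independent copy of $g$, and let $\xi$ be an independent standard normal variable.

The pair $(g+\xi h,g'+\xi h)$ has the same marginals as $(f,f')$. By \eqref{cross}, its cross-covariance on $\Lambda_\rho$ is smaller. Apply \eqref{formula} to the increasing functionals $F=G=\langle mT\rangle$ and let $m\to\infty$. With $\psi(t)=\Prob[T(g+th)>0]$, this gives
\[
\Prob[T(f)>0,\ T(f')>0]\ge\E[\psi(\xi)^2].
\]
Since $\Prob[T(f)>0]=\Prob[T(f')>0]=\E[\psi(\xi)]$, the covariance in the statement is at least $\Var\psi(\xi)$.

Now let $s=BC_1/\theta$, so that $sh\ge B\rho^{-\alpha/2}$ on $\Lambda_\rho$. If $T(f-sh)>0$, then $T(f)>B\rho^{-\alpha/2}$. Hence, by Cauchy--Schwarz,
\begin{align*}
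\Prob\big[0<T(f)\le B\rho^{-\alpha/2}\big]&\le\E[\psi(\xi)]-\E[\psi(\xi-s)]\\
&=\Cov\big(\psi(\xi),\,1-e^{-s\xi-s^2/2}\big)\le e^{s^2/2}\big(\Var\psi(\xi)\big)^{1/2}.\qedhere
\end{align*}
\end{proof}

\subsection{Pivotal boxes}

For $r,S,R>0$ and $x\in\Lat$ with $x+\Lambda_r\subset\Lambda_R$, let $\Piv_x(r,S,R)$ be the event that
\begin{itemize}
\item $|f|\le S$ on $x+\Lambda_r$;
\item inside $\Lambda_R$, the box $x+\Lambda_r$ is joined to the left and right sides by positive paths, and to the top and bottom sides by negative paths.
\end{itemize}
The following bound is a form of the argument of \cite{CCFS}. Related Gaussian Russo inequalities appear in \cite{DM}.

\begin{proposition}\label{pivotal}
For all $r,S>0$ and $\ep\in(0,1)$ there is a constant $C$, which may depend on $f$, such that for every large enough $R$,
\[
\min_{x\in\Lat\cap\Lambda_{R/4}}\Prob[\Piv_x(r,S,R)]\le C R^{(\alpha/2-2)(1-\ep)}.
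\]
\end{proposition}

\begin{proof}
Let $\cE$ be the event that a positive path crosses $\Lambda_R$ from left to right. Take $h$ as in condition 3 of Definition~\ref{def}. For $x\in\Lat$, the function $h_x=h(\cdot-x)$ belongs to $\cH$ and has the same norm as $h$.

The decay of $h$ gives $\sum_{x\in\Lat}h_x\le C'$ for some constant $C'$. By Lemma~\ref{shift}, the function
\[
C'C_1R^{\alpha/2}w_R-\sum_{x\in\Lat\cap\Lambda_{R/4}}h_x
\]
is non-negative on $\Lambda_R$. The properties of \eqref{deriv} then give
\[
\sum_{x\in\Lat\cap\Lambda_{R/4}}\partial_{h_x}\Prob[\cE]\le C'C_1R^{\alpha/2}.
\]
The number of terms is of order $R^2$, so one of them satisfies
\begin{equation}\label{onepoint}
\partial_{h_x}\Prob[\cE]\le C''R^{\alpha/2-2}.
\end{equation}

Fix such an $x$ and write $f=f^\perp+\xi h_x/\|h\|$, where $\xi=\xi_{h_x}/\|h\|$ is standard normal and independent of $f^\perp$. Since $h_x\ge0$, there is a function $\tau\in[-\infty,\infty]$ of $f^\perp$ such that $f^\perp+th_x/\|h\|$ belongs to $\cE$ for $t>\tau$ and does not for $t<\tau$. If $\varphi$ denotes the standard normal density, then \eqref{deriv} reads
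\begin{equation}\label{density}
\partial_{h_x}\Prob[\cE]=\|h\|\,\E[\varphi(\tau)].
\end{equation}

Suppose that $\Piv_x(r,S,R)$ occurs. The function $f+2Sh_x$ is positive on the box and on the two positive paths, so it belongs to $\cE$. The function $f-2Sh_x$ is negative on the box and on the two negative paths, so it does not. Thus $|\xi-\tau|\le b:=2S\|h\|$. For finite $\tau$ we have
\[
\Prob\big[\,|\xi-\tau|\le b\ \big|\ f^\perp\big]\le2b\,e^{b|\tau|}\varphi(\tau)\le C(b,\ep)\,\varphi(\tau)^{1-\ep},
\]
and for infinite $\tau$ the left-hand side vanishes. By Jensen's inequality,
\[
\Prob[\Piv_x(r,S,R)]\le C(b,\ep)\,\E[\varphi(\tau)]^{1-\ep}.
\]
We conclude with \eqref{density} and \eqref{onepoint}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{A Harris inequality at the critical level}

Theorem~\ref{main} follows from the next result, which does not mention Bernoulli percolation.

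\begin{theorem}\label{general}
Let $\alpha\in(0,2)$ and $A\ge1$, let $M\ge5$ be an integer, and let $p>2M^{\alpha/2-2}$. There is $\delta_0=\delta_0(\alpha,A,M,p)>0$ such that, for every field of type $(\alpha,A)$, infinitely many integers $r$ satisfy
\[
\Prob[\cA(r)]<p\qquad\text{or}\qquad\max\big(c^+(r),c^-(r)\big)>\delta_0.
\]
In particular, if $c^\pm(r)\to0$, then $\liminf_{r\to\infty}\Prob[\cA(r)]\le2M^{\alpha/2-2}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\alpha<3/2$, we have $\alpha/2-2<-5/4$. By Proposition~\ref{bernoulli} we can choose $M$, depending only on $\alpha$, such that $\Prob_\T[\cA(r)]\ge4M^{\alpha/2-2}$ for all large $r$. Apply Theorem~\ref{general} with $p=3M^{\alpha/2-2}$. Our five patterns are those of $\cA(1)$, of $\cA^\pm(1)$, and of the intersections of $\cA^\pm(1)$ with their translates by $12Me_1$.

Let $r$ be a large integer given by Theorem~\ref{general}. In the first case, the two probabilities of $\cA(r)$ differ by at least $M^{\alpha/2-2}$.

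In the second case, $c^+(r)>\delta_0$, say. In both models $\cA^+(r)$ has the same probability as its translate, and under $\Prob_\T$ the two events are independent. So if $\Delta_1$ is the difference between the two probabilities of $\cA^+(r)$, and $\Delta_2$ is the same difference for the intersection, then $|\Delta_2|+2|\Delta_1|>\delta_0$.

The theorem follows with $\delta=\min(M^{\alpha/2-2},\delta_0/3)$.
\end{proof}

\subsection{Proof of Theorem~\ref{general}}

\paragraph{Choice of the constants.}
We may assume that $p\le1$. Fix $q$ with $2M^{\alpha/2-2}<q<p$, and then $B$ so large that
\begin{equation}\label{choiceB}
\frac{2A}{B^2}\sum_{m\ge1}M^{-\alpha m/2}\le\frac{q^2}{16}.
\end{equation}
Let $C_2=C_2(\alpha,A,B(3M)^{\alpha/2})$ be given by Proposition~\ref{margin}, and define $\delta_0$ by $2C_2\sqrt{\delta_0}=p-q$. These constants depend only on $\alpha,A,M,p$.

Suppose that the conclusion fails for some field $f$ of type $(\alpha,A)$. Then $\Prob[\cA(r)]\ge p$ and $c^\pm(r)\le\delta_0$ for all large integers $r$. Apply Proposition~\ref{margin} with $\rho=3Mr$, once to $f$ and once to $-f$. We obtain an integer $r_1\ge r_*$ such that, for all integers $r\ge r_1$,
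\begin{equation}\label{robust}
\Prob\big[T_r^+(f)>Br^{-\alpha/2},\ T_r^-(f)>Br^{-\alpha/2}\big]\ge p-2C_2\sqrt{\delta_0}=q.
\end{equation}

\paragraph{Multiplying the scales.}
For $k\ge1$ set $r_k=M^{k-1}r_1$, $D_k^\pm=D^\pm(r_k)$, $\lambda_k=r_k^{\alpha/2}/B$, and
\[
U_k=\langle\lambda_kT^+_{r_k}\rangle,\qquad V_k=\langle\lambda_kT^-_{r_k}\rangle.
\]
Then $U_k$ is increasing and $V_k$ is decreasing, and they are $\lambda_k$-Lipschitz on $D_k^+$ and $D_k^-$ respectively. The product $U_kV_k$ vanishes outside $\cA(r_k)$, and $\E[U_kV_k]\ge q$ by \eqref{robust}.

For $1\le j<k$, Lemma~\ref{geometry} gives $\kappa_{jk}\le Ar_k^{-\alpha}$, hence
\[
\lambda_j\lambda_k\kappa_{jk}\le AB^{-2}M^{-\alpha(k-j)/2}.
\]
By \eqref{choiceB}, for every $k\ge1$,
\begin{equation}\label{rows}
\sum_{j\ge1,\ j\ne k}\lambda_j\lambda_k\kappa_{jk}\le\frac{q^2}{16}.
\end{equation}

We add one more index to control the field in the central box. For $S>0$, let $D_0^\pm=\Lambda_{2r_1}$, $\lambda_0=1/S$, and
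\[
U_0=\Big\langle2+\frac1S\min_{\Lambda_{2r_1}}f\Big\rangle,\qquad
V_0=\Big\langle2-\frac1S\max_{\Lambda_{2r_1}}f\Big\rangle.
\]
The product $U_0V_0$ equals $1$ if $|f|\le S$ on the box, and vanishes unless $|f|\le2S$ on the box.

For $k\ge2$, the sets $D_k^\pm$ are at distance at least $r_k$ from $\Lambda_{2r_1}$, so $\kappa_{0k}\le Ar_k^{-\alpha}$. Also $\kappa_{01}\le\sup K$. Therefore $\sum_{k\ge1}\lambda_k\kappa_{0k}$ is finite, and it does not depend on $S$. We fix $S$ so large that
\begin{equation}\label{rowzero}
\E[U_0V_0]\ge q\qquad\text{and}\qquad\sum_{k\ge1}\lambda_0\lambda_k\kappa_{0k}\le\frac{q^2}{16}.
\end{equation}

By \eqref{rows} and \eqref{rowzero}, Theorem~\ref{local} applies to $J=\{0,\dots,n\}$ with the parameter $q$. For every $n\ge1$ it gives
\begin{equation}\label{product}
\Prob\Big[\big\{|f|\le2S\text{ on }\Lambda_{2r_1}\big\}\cap\bigcap_{k=1}^n\cA(r_k)\Big]\ge(q/2)^{n+1}.
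\end{equation}

\paragraph{Counting pivotal boxes.}
Let $R=2r_{n+1}$ and $x\in\Lat\cap\Lambda_{R/4}$, and suppose that the translate by $x$ of the event in \eqref{product} occurs. By Lemma~\ref{geometry}, a positive path joins $x+\Lambda_{2r_1}$ to the right side of $x+O(r_n)$ inside $x+(\Lambda_{R/2}\cup O(r_n))$.

The square $x+\Lambda_{R/2}$ lies in $\Lambda_{3R/4}$. The corridor $x+O(r_n)$ lies in $[R/4,\infty)\times[-R/2,R/2]$, and its right side has abscissa at least $5R/4$. So the path reaches $\partial\Lambda_R$, and does so for the first time on the right side. The same reasoning applies in the three other directions, with the appropriate signs. Hence $\Piv_x(2r_1,2S,R)$ occurs.

By translation invariance, \eqref{product} and Proposition~\ref{pivotal}, for every $\ep\in(0,1)$ and all large $n$,
\[
(q/2)^{n+1}\le C\,(2r_1M^n)^{(\alpha/2-2)(1-\ep)},
\]
where $C$ does not depend on $n$. Taking $n$-th roots, and letting $n\to\infty$ and then $\ep\to0$, we find $q\le2M^{\alpha/2-2}$. This contradicts the choice of $q$. \qed

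\section{Proof of Theorem~\ref{local}}\label{prooflocal}

Write $F_k=U_kV_k$. For $N\subset J$, let $Z(N)=\E\big[\prod_{j\in N}F_j(f)\big]$, with $Z(\emptyset)=1$.

\begin{lemma}\label{onestep}
For every $N\subset J$ and $k\in J\setminus N$,
\[
Z(N\cup\{k\})\ge\E[F_k(f)]\,Z(N)-2\sum_{j\in N}\lambda_j\lambda_k\kappa_{jk}\,Z(N\setminus\{j\}).
\]
\end{lemma}

\begin{proof}
By Section~\ref{interp}, we may assume that each $U_j$ and each $V_j$ is a smooth function of the values of $f$ at finitely many points of $D_j^+$ and $D_j^-$ respectively, and satisfies \eqref{gradient} with $\lambda=\lambda_j$.

Apply \eqref{formula} to $F=F_k$ and $G=\prod_{j\in N}F_j$, taking for $X^1=Y^1$ the vector of these values and for $X^0,Y^0$ two independent copies of it. Then $C^1=K$ and $C^0=0$, and the left-hand side of \eqref{formula} is $Z(N\cup\{k\})-\E[F_k]Z(N)$. On the right-hand side,
\[
\partial_xF=V_k\,\partial_xU_k+U_k\,\partial_xV_k,\qquad
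\partial_yG=\sum_{j\in N}\big(V_j\,\partial_yU_j+U_j\,\partial_yV_j\big)\prod_{i\in N\setminus\{j\}}F_i.
\]
Expand the product. The terms containing $\partial_xU_k\,\partial_yU_j$ or $\partial_xV_k\,\partial_yV_j$ are non-negative, and $K\ge0$, so they can be discarded.

A term containing $\partial_xU_k\,\partial_yV_j$ vanishes unless $(x,y)\in D_k^+\times D_j^-$, in which case $K(x,y)\le\kappa_{jk}$. By \eqref{gradient}, the sum of these terms over $x$ and $y$, weighted by $K(x,y)$, is at least
\[
-\lambda_k\lambda_j\kappa_{jk}\prod_{i\in N\setminus\{j\}}F_i(Y^s).
\]
The same bound holds for the terms containing $\partial_xV_k\,\partial_yU_j$. Since $Y^s$ has the same law as $Y^1$, the last product has expectation $Z(N\setminus\{j\})$ for every $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
We show by induction on $|N|$ that
\begin{equation}\label{induction}
Z(N\cup\{k\})\ge\frac p2\,Z(N)\qquad\text{for all }k\notin N.
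\end{equation}
For $N=\emptyset$ this follows from $\E[F_k]\ge p$. In general, the induction hypothesis gives $Z(N\setminus\{j\})\le\frac2pZ(N)$ for every $j\in N$. By Lemma~\ref{onestep},
\[
Z(N\cup\{k\})\ge\Big(p-2\cdot\frac{p^2}{8}\cdot\frac2p\Big)Z(N)=\frac p2\,Z(N).
\]
Adding the elements of $J$ one at a time in \eqref{induction} yields $Z(J)\ge(p/2)^{|J|}$.
\end{proof}

\appendix
\section{The examples}\label{app}

\paragraph{The non-degeneracy condition.}
Suppose that $f$ is stationary and that its spectral measure dominates a positive multiple of Lebesgue measure on a neighbourhood of $0$. Then $\cH$ contains every real function whose Fourier transform is smooth and supported in that neighbourhood. Take a Schwartz function $u$ with $u(0)\ne0$ and compactly supported Fourier transform. For $L$ large, $h(x)=2|u(x/L)|^2/|u(0)|^2$ satisfies condition 3 of Definition~\ref{def}.

We also use that if $f$ is the sum of two independent fields, then $\cH$ contains the Cameron--Martin space of each summand.

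\begin{proof}[Proof of Corollary~\ref{cor}]
In the first two examples the covariance is positive and asymptotic to a positive multiple of $|x-y|^{-\alpha}$. So conditions 1 and 2 of Definition~\ref{def} hold with $A=2$. The identity
\[
(1+|x|^2)^{-\alpha/2}=\frac1{\Gamma(\alpha/2)}\int_0^\infty t^{\alpha/2-1}e^{-t}e^{-t|x|^2}\,dt
\]
shows that both fields have an independent summand whose covariance $K_1(x-y)$ is a positive multiple of the part of this integral over $t\in[1,2]$. The function $K_1$ belongs to $\cH$, is everywhere positive and has Gaussian decay. Large multiples of it satisfy condition 3.

The third model is the sign of $\zeta(v)+\ep g(v)$, where the $\zeta(v)$ are standard normal variables, independent of each other and of $g$. Let $f$ be the piecewise affine interpolation of this lattice field, as in the definition of $\Prob_\T$. Its covariance is non-negative and asymptotic to $\ep^2|x-y|^{-\alpha}$. The space $\cH$ contains the interpolation of every finitely supported function on $\T$, which gives condition 3.

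All three fields are thus of type $(\alpha,2)$, and Theorem~\ref{main} applies.
\end{proof}

\end{document}
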